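\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,cite}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\ii}{{\rm i}}
\newcommand{\sk}{\mathfrak{s}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
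\newtheorem*{OP}{Open Problem}
\numberwithin{equation}{section}

\title{\bf Exact finite-time laws on a torus:\\
The O'Connell--Yor polymer and the stochastic heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The stochastic heat equation $\partial_tu=\frac12\partial_x^2u+u\dot W$ on a torus has a natural discretization in time, the O'Connell--Yor polymer on a cylinder. We find the exact law of that polymer for every circumference, every number of steps, and every finitely supported initial measure. Its joint Laplace transform at finitely many points, taken with an explicit and removable weight, is an absolutely convergent contour integral of Gamma functions and Gaussians. No Bethe equations appear. More generally, its space-time Laplace transforms are thermal correlation functions of the open quantum Toda chain. We deduce a formula for the finite-time law of the stochastic heat equation on the torus, in the form of a limit of these integrals, and a solution of the O'Connell--Yor polymer on the line for general initial data.
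\end{abstract}

\tableofcontents

\section{Introduction}

Fix $L>0$, write $\T=\R/(L\Z)$, and let $u$ solve the parabolic Anderson model
\begin{equation}\label{SHE}
\partial_tu(t,x)=\tfrac12\partial_x^2u(t,x)+u(t,x)\dot W(t,x)
\qquad\text{on $(0,\infty)\times\T$},\qquad u(0)=f.
\end{equation}
Here $\dot W$ is space-time white noise and $f$ is a finite measure. The logarithm of $u$ is the Hopf--Cole solution of the periodic KPZ equation.

Khoshnevisan, Kim, and Mueller \cite{KKM} proved that $t^{-1}\log u(t,x)$ tends to a negative constant, almost surely and uniformly in $x$. [Their linear equation with noise strength $Q$ becomes \eqref{SHE}, with $L=Q^2$, in the variables $(Q^4t/2,Q^2x/2)$.] Gu and Komorowski \cite{GK} showed that the fluctuations are Gaussian, Dunlap, Gu, and Komorowski \cite{DGK} found how their size depends on $L$, and Brunet and Derrida \cite{BD} predicted the higher cumulants. These are all asymptotic features of one object, the law of $u(t)$. On the line, the one-point law for a point source has been known exactly since 2010; see \cite{ACQ,SS}. No counterpart has been available in finite volume; see the discussion of Barraquand and Le Doussal \cite[\S1.1]{BLD}.

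We solve this problem exactly for a discretization of \eqref{SHE} in time, and recover \eqref{SHE} in the limit. Under $\P_\nu$, let $B=(B_1,\ldots,B_n)$ be a Brownian motion on $[0,L]$ with drift $\nu\in\R^n$. Extend it to $\R$ by $B(x+L)=B(x)+B(L)$, and view $f$ as a periodic measure on $\R$. For $1\le j\le n$ define
\begin{equation}\label{Z}
Z_j(x)=\int_{y_0<y_1<\cdots<y_j=x}
\exp\bigg(\sum_{i=1}^j\{B_i(y_i)-B_i(y_{i-1})\}\bigg)
f(\d y_0)\,\d y_1\cdots\d y_{j-1}.
\end{equation}
This is the partition function of the O'Connell--Yor polymer \cite{OY} on a cylinder, where paths may wind any number of times. It is the periodic solution of $\d Z_j=Z_{j-1}\,\d x+Z_j\circ\d B_j$, with $Z_0=f$. When the drifts are very negative, that equation is an implicit time step for \eqref{SHE} in a moving frame.

Let $Y_n$ be defined as $Z_n$, but with every step $y_i-y_{i-1}$ restricted to $(0,L]$. Summing $n$ geometric series gives
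\begin{equation}\label{Delta}
Z_n=Y_n/\Delta,\qquad\text{where}\qquad
\Delta=\prod_{j=1}^n\big(1-\e^{B_j(L)}\big)_+ .
\end{equation}
Expressions such as $\Delta^{-1}\e^{-Z_n(x)}$ are understood to vanish when $\Delta=0$.

To describe the law of $Z_n$, choose points $0<x_1<\cdots<x_m<L$, weights $s_1,\ldots,s_m>0$, and signs $\epsilon_1,\ldots,\epsilon_m\in\{-1,1\}$ that are not all equal. We call $x_k$ a \emph{source} if $\epsilon_k=-1$ and a \emph{probe} if $\epsilon_k=1$, and set
\begin{equation}\label{fg}
f=\sum_{k:\,\epsilon_k=-1}s_k\delta_{x_k},\qquad
g=\sum_{k:\,\epsilon_k=1}s_k\delta_{x_k}.
\end{equation}
The index $k$ is read modulo $m$. The arcs between the points have lengths $\ell_k=x_{k+1}-x_k$ for $k<m$, and $\ell_m=L+x_1-x_m$. For $\lambda,\mu\in\CC^n$ write $[\lambda]=\sum_i\lambda_i$ and $\lambda\cdot\mu=\sum_i\lambda_i\mu_i$, and define
\begin{equation}\label{GV}
G(\lambda)=\prod_{i,j=1}^n\Gamma(\nu_j-\lambda_i),\qquad
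\cV_k(\mu,\lambda)=s_k^{\epsilon_k([\mu]-[\lambda])}
\prod_{i,j=1}^n\Gamma\big(\epsilon_k(\lambda_i-\mu_j)\big).
\end{equation}
The contour $\cC_c=(c+\ii\R)^n$ carries the (positive) Sklyanin measure
\[
\sk(\d\lambda)=\frac1{n!}\prod_{i\ne j}\frac1{\Gamma(\lambda_i-\lambda_j)}
\prod_{i=1}^n\frac{\d\lambda_i}{2\pi\ii}.
\]
Since the signs are not all equal, there are real numbers $c_1,\ldots,c_m$ such that
\begin{equation}\label{c}
\epsilon_k(c_k-c_{k-1})>0\quad\text{and}\quad c_k<\min_j\operatorname{Re}\nu_j
\qquad\text{for every $k$}.
\end{equation}
With any such choice, and with $\lambda^0=\lambda^m$, put
\begin{equation}\label{I}
\cI_n(\nu;f,g)=\int_{\cC_{c_1}\times\cdots\times\cC_{c_m}}
\prod_{k=1}^m\cV_k(\lambda^{k-1},\lambda^k)\,
G(\lambda^k)^{(\epsilon_k-\epsilon_{k+1})/2}\,
\e^{\ell_k\lambda^k\cdot\lambda^k/2}\,\sk(\d\lambda^k).
\end{equation}
The integral converges absolutely, because the Gamma factors grow at most exponentially along the contours. The following is our main result.

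\begin{theorem}\label{th:main}
For all $L>0$, $n\ge1$, $\nu\in\R^n$, and $f,g$ as in \eqref{fg},
\[
\E_\nu\Big[\Delta^{-1}\e^{-\langle g,Z_n\rangle}\Big]
=\e^{-L\nu\cdot\nu/2}\,\cI_n(\nu;f,g).
\]
\end{theorem}

For example, take a unit source at the origin and $0<x<L$. After a rotation of $\T$, the theorem says that
\begin{equation}\label{onepoint}
\E_\nu\Big[\Delta^{-1}\e^{-sZ_n(x)}\Big]
=\iint s^{[\mu]-[\lambda]}\,
\e^{\{x\mu\cdot\mu+(L-x)\lambda\cdot\lambda-L\nu\cdot\nu\}/2}
\prod_{i,j=1}^n\frac{\Gamma(\lambda_i-\mu_j)^2\,\Gamma(\nu_j-\lambda_i)}{\Gamma(\nu_j-\mu_i)}
\,\sk(\d\lambda)\,\sk(\d\mu),
\end{equation}
where $\operatorname{Re}\mu_i<\operatorname{Re}\lambda_i<\min_j\nu_j$.

\begin{remark}
The weight $\Delta^{-1}$ loses no information. By the Cameron--Martin formula, Theorem \ref{th:main} states that $\nu\mapsto\cI_n(\nu;f,g)$ is the Laplace transform of the function
\[
b\mapsto\frac{\e^{-b\cdot b/(2L)}}{(2\pi L)^{n/2}\prod_j(1-\e^{b_j})}\,
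\E\Big[\e^{-\langle g,Z_n\rangle}\;\Big|\;B(L)=b\Big]
\qquad\text{on $(-\infty,0)^n$}.
\]
Inversion in $\nu$ gives the unweighted Laplace transform of the polymer with prescribed total increments $B(L)$.
\end{remark}

In the limit that leads to \eqref{SHE}, the weight disappears on its own.

\begin{theorem}[The parabolic Anderson model]\label{th:SHE}
Let $t>0$, let $f,g$ be as in \eqref{fg}, and let $u$ solve \eqref{SHE}. For large integers $N$ put $a=NL/t$, $n=\lfloor a^2t\rfloor$, and $\nu_1=\cdots=\nu_n=-a-\frac12$. Then
\[
\E\,\e^{-\langle g,u(t)\rangle}
=\lim_{N\to\infty}\e^{-L\nu\cdot\nu/2}\,\cI_n(\nu;f,a^ng).
\]
\end{theorem}

Since $u(t,x)$ is continuous in $L^2(\Omega)$ as a function of $x$ and of $f$, this determines the law of $u(t)$ for every finite initial measure.

On the line, O'Connell \cite{OC} solved the polymer for a single source. By letting $L\to\infty$ we can treat any number of sources.

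\begin{corollary}[The polymer on the line]\label{co:line}
Define $Z_n^{\R}$ by \eqref{Z}, with neither $B$ nor $f$ extended periodically. If $\epsilon_1=-1$ and $\epsilon_m=1$, then, with $\lambda^0=\lambda^m=\nu$,
\[
\E_\nu\,\e^{-\langle g,Z_n^{\R}\rangle}
=\e^{-(x_m-x_1)\nu\cdot\nu/2}
\int_{\cC_{c_1}\times\cdots\times\cC_{c_{m-1}}}
\prod_{k=1}^m\cV_k(\lambda^{k-1},\lambda^k)
\prod_{k=1}^{m-1}G(\lambda^k)^{(\epsilon_k-\epsilon_{k+1})/2}
\e^{\ell_k\lambda^k\cdot\lambda^k/2}\,\sk(\d\lambda^k).
\]
\end{corollary}

The condition on the signs costs no generality, since paths move to the right. The case $m=2$ is O'Connell's formula for the Laplace transform.

Let us compare these results with earlier work. Exact finite-time height distributions on a ring are known at zero temperature. They were found for TASEP by Prolhac \cite{Pro} and by Baik and Liu \cite{BL1,BL2}, and general initial data are treated by Baik, Liao, and Liu \cite{BLL}. Aggarwal, Corwin, and Schmid \cite{ACS} constructed the associated periodic directed landscape. The TASEP formulas rely on a decoupling of the Bethe equations that fails at positive temperature.

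For ASEP and $q$-TAZRP on a ring, Liu, Saenz, and Wang \cite{LSW} wrote the transition probabilities as infinite sums of contour integrals. Imamura, Mucciconi, and Sasamoto \cite{IMS} and He and Wheeler \cite{HW} solved cylindrical models whose parameters change geometrically with each turn. Corwin, Gu, and Sorensen \cite{CGS} used periodic Pitman transforms, which are closely related to the map $Z_{j-1}\mapsto Z_j$, to describe jointly invariant measures. On the line, formulas at several points for a single source appear in Nguyen and Zygouras \cite{NZ}. To our knowledge, Theorem \ref{th:main} is the first closed formula for the finite-time law of a positive-temperature polymer on a homogeneous cylinder.

The proof reads $x$ as time. The vector $(Z_1(x),\ldots,Z_n(x))$ then follows a random affine flow, and the periodic solution is the fixed point of one turn of that flow. As in the trace formulas of Atiyah and Bott \cite{AB}, the trace of the transition operator localizes at the fixed point, with Jacobian $\Delta$. O'Connell \cite{OC} intertwined the flow with the quantum Toda chain. His intertwining operator describes only special initial laws, whereas a trace requires all of them, so it has to be inverted. Dieker and Warren \cite{DW} carried out such an inversion at zero temperature with determinants.

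Our main observation is that O'Connell's operator is one half of a product of $n$ Baxter operators. The other half supplies the inverse, and it also turns a source into a multiplication operator. This is Theorem \ref{th:factor}. It leads to a trace formula for probes at arbitrary space-time points, Theorem \ref{th:trace}, from which we deduce Theorem \ref{th:main}.

\begin{OP}
For \eqref{SHE} itself our answer is a limit, and we have not evaluated that limit in closed form. By Cauchy's determinant identity, the interaction in \eqref{onepoint} is
\[
\frac{\prod_{i,j}\Gamma(\lambda_i-\mu_j)^2}
{\prod_{i\ne j}\Gamma(\lambda_i-\lambda_j)\Gamma(\mu_i-\mu_j)}
=\det\bigg(\frac1{\lambda_i-\mu_j}\bigg)^{2}
\prod_{i,j}\frac{\Gamma(1+\lambda_i-\mu_j)^2}
{\Gamma(1+\lambda_i-\lambda_j)\Gamma(1+\mu_i-\mu_j)}.
\]
Without the last product, \eqref{onepoint} would be a Taylor coefficient of a Fredholm determinant. Is there a convergent expansion for $\E\,\e^{-su(t,x)}$ that accounts for this product and is free of $n$?
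\end{OP}

We end the Introduction with some notation. We write $\langle g,F\rangle=\int F\,\d g$, and $p_t$ is the heat kernel of $\frac12\partial_x^2$ on $\T$. For $y\le x$, let $M_{y,x}$ be the matrix that maps $z(y)$ to $z(x)$ for solutions of
\begin{equation}\label{flow}
\d z_j=z_{j-1}\,\d x+z_j\circ\d B_j\qquad[1\le j\le n,\ z_0=0].
\end{equation}
It is lower triangular, its diagonal entries are $\e^{B_j(x)-B_j(y)}$, and its entries below the diagonal are positive when $y<x$. Finally, \eqref{Delta} and the inequality $v\e^{-v}\le1$ give
\begin{equation}\label{dom}
\Delta^{-1}\e^{-\langle g,Z_n\rangle}\le\langle g,Y_n\rangle^{-1}
\le C\exp\Big(C\max_j\sup_{[0,L]}|B_j|\Big),
\end{equation}
where $C$ depends only on $(n,L,f,g)$.

\section{Proof of Theorem \ref{th:SHE} and Corollary \ref{co:line}}

In this section we assume Theorem \ref{th:main} and derive its two consequences. Let $a,n,\nu$ be as in Theorem \ref{th:SHE}. Constants may depend on $(t,L,f,g)$, but not on $N$.

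We first build $B$ from $\dot W$. The formula
\[
\xi(\{j\}\times A)=a\,W\big(((j-1)a^{-2},ja^{-2}]\times(A-j/a)\big)
\]
defines a white noise on $\mathbb{D}=\{1,\ldots,n\}\times\T$. For $0\le x-y\le L$ we set $B_j(x)-B_j(y)=\xi(\{j\}\times(y,x])-(a+\frac12)(x-y)$.

Suppose for now that $f=\delta_y$. Identify a path $y_0<\cdots<y_n=x$ whose steps are at most $L$ with the set $\gamma=\bigcup_j\{j\}\times(y_{j-1},y_j]\subset\mathbb{D}$, which has measure $|\gamma|=y_n-y_0$. Then
\begin{equation}\label{path}
a^nY_n(x)=\int\e^{\xi(\gamma)-|\gamma|/2}\,\varpi(\d\gamma),
\qquad\varpi(\d\gamma)=a^n\e^{-a|\gamma|}f(\d y_0)\,\d y_1\cdots\d y_{n-1}.
\end{equation}
Let $\rho_j$ be the density on $\T$ of a sum of $j+1$ independent exponential variables of rate $a$. Gamma densities are unimodal, so Stirling's formula yields
\begin{gather}
\sup_{\T}\rho_j\le L^{-1}+Ca(1+j)^{-1/2},\label{rho1}\\
\lim_{N\to\infty}\ \max_{\delta a^2\le j\le n}\ \sup_{w\in\T}
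\big|\rho_j(w+j/a)-p_{j/a^2}(w)\big|=0\qquad\text{for every $\delta>0$}.\label{rho2}
\end{gather}
The next result is a periodic version of the intermediate disorder limit of \cite{AKQ,Nica}, and we prove it by the same method.

\begin{proposition}\label{pr:conv}
For all $x,y\in\T$ and $f=\delta_y$, we have $a^nY_n(x)\to u(t,x)$ in $L^2(\Omega)$ as $N\to\infty$.
\end{proposition}

\begin{proof}
By \eqref{path}, the $k$th Wiener chaos of $a^nY_n(x)$ is $1/k!$ times the multiple integral of
\[
F_k\big((j_1,w_1),\ldots,(j_k,w_k)\big)
=\varpi\{\gamma:\ \gamma\text{ contains all $k$ points}\}.
\]
Put $(j_0,w_0)=(1,y)$, $(j_{k+1},w_{k+1})=(n,x)$, and $d_l=j_{l+1}-j_l$. Cut a path at the $k$ points and drop the restriction on its steps. This shows that the paths which visit the points in the listed order have mass at most
\[
\widetilde F_k=a^{-k}\prod_{l=0}^k\rho_{d_l}(w_{l+1}-w_l).
\]
Points in the same row must be visited in cyclic order, so at most $2^k$ orders are possible. By the Cauchy--Schwarz inequality, the second moment of the $k$th chaos is at most $2^k\sum_{j_1\le\cdots\le j_k}\int\widetilde F_k^2\,\d w$.

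Bound one factor $\widetilde F_k$ by \eqref{rho1}. The integral of the other is $a^{-k}\rho_{n-1+k}(x-y)\le Ca^{-k}$. For $k\ge1$ the second moment is therefore at most
\begin{equation}\label{chaos}
C^ka^{1-k}\sum_{d_0+\cdots+d_k=n-1}\ \prod_{l=0}^k(1+d_l)^{-1/2}
\le\frac{C_1^k\,a^{1-k}(n+k)^{(k-1)/2}}{\Gamma((k+1)/2)}
\le C_2^k\Big(\frac1k+\frac1{a^2}\Big)^{(k-1)/2},
\end{equation}
by comparison with a Dirichlet integral. This is at most $2^{-k}$ once $k$ and $N$ are both large, so it suffices to treat each chaos separately.

Fix $k$ and $\delta>0$. The terms of \eqref{chaos} with $\min_ld_l\le\delta a^2$ contribute $O(\sqrt\delta)+o(1)$. For the remaining terms, a step longer than $L$ forces one of the $n+k$ pieces of the cut path to be longer than $L/2$. Hence
\[
0\le a^k(\widetilde F_k-F_k)\le(n+k)\e^{-aL/2}(Ca)^{k+1}\to0 .
\]
As a kernel against $\dot W$ at the points $(t_l,v_l)$, the $k$th chaos is $a^kF_k$ evaluated at $j_l=\lceil a^2t_l\rceil$ and $w_l=v_l+j_l/a$. Since $n/a=NL+O(1/a)$, it follows from \eqref{rho2} that this kernel converges in $L^2$ to
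\[
\prod_{l=0}^kp_{t_{l+1}-t_l}(v_{l+1}-v_l),\qquad
0=t_0<\cdots<t_{k+1}=t,\quad v_0=y,\quad v_{k+1}=x.
\]
That is the $k$th chaos kernel of $u(t,x)$.
\end{proof}

\begin{proof}[Conditional proof of Theorem \ref{th:SHE}]
Let $X_N=a^n\langle g,Y_n\rangle$. By Theorem \ref{th:main}, the quantity under the limit equals $\E[\Delta^{-1}\e^{-X_N/\Delta}]$. By Proposition \ref{pr:conv} and linearity, $X_N\to\langle g,u(t)\rangle$ in probability.

On the event $A_N=\{\max_jB_j(L)\le-aL/2\}$ we have $1-n\e^{-aL/2}\le\Delta\le1$, and $\P(A_N^c)\le n\e^{-a^2L/8}$. So the contribution of $A_N$ converges to $\E\,\e^{-\langle g,u(t)\rangle}$.

To bound the rest, keep one source and one probe, and keep in \eqref{path} only the paths with $at<|\gamma|\le at+L$. By the local central limit theorem their $\varpi$-mass stays bounded away from zero. Jensen's inequality then gives $\E X_N^{-2}\le C\e^{3at}$. By the first inequality in \eqref{dom} and the Cauchy--Schwarz inequality, $A_N^c$ contributes at most $C\sqrt n\exp(\frac32at-\frac1{16}a^2L)$, which tends to zero.
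\end{proof}

\begin{proof}[Conditional proof of Corollary \ref{co:line}]
Both sides are analytic in $\nu$, the left side by the Cameron--Martin formula. We may thus assume that the $\nu_j$ are distinct points of $(-\frac12,-\frac14)$. Keep $x_1,\ldots,x_m$ fixed, use one Brownian motion on $[0,\infty)$ for all $L$, and let $L\to\infty$ in Theorem \ref{th:main}.

The drifts are negative, so $M_{y,L}\to0$ a.s.\ for every $y$. Hence $\Delta\to1$ and
\[
(Z_j(0))_{j\le n}=(I-M_{0,L})^{-1}\sum_{k:\,\epsilon_k=-1}s_kM_{x_k,L}e_1\to0,
\]
where $e_1=(1,0,\ldots,0)$. It follows that $\langle g,Z_n\rangle\to\langle g,Z_n^{\R}\rangle$. Also $\langle g,Y_n\rangle\ge\langle g,Z_n^{\R}\rangle$, and the reciprocal of the latter is integrable. By \eqref{dom}, the left side of Theorem \ref{th:main} converges to $\E_\nu\,\e^{-\langle g,Z_n^{\R}\rangle}$.

On the right side, move the coordinates of $\lambda^m$ to the imaginary axis one at a time. The only poles crossed are those of $G(\lambda^m)$ at $\nu_1,\ldots,\nu_n$. No two coordinates pick up the same pole, because the density of $\sk$ vanishes when two coordinates agree. The $n!$ complete residues of $G\,\d\sk$ together form a unit mass at $\lambda^m=\nu$, and they give the asserted integral. Every other term misses some $\nu_j$, and is $O(\e^{-L\nu_j^2/2})$ after multiplication by $\e^{-L\nu\cdot\nu/2}$.
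\end{proof}

\section{A factorization theorem}

From now until the last step of the paper, $\nu\in\CC^n$ satisfies
\begin{equation}\label{half}
\operatorname{Re}\nu_1=\cdots=\operatorname{Re}\nu_n=\tfrac12,
\end{equation}
and $\E_0$ is the expectation for zero drift. Let $\cK=L^2((0,\infty)^n,\d z)$ and $\cH=L^2(\R^n,\d h)$. On $\cK$ we consider the semigroup
\[
(P_\ell\phi)(z)=\E_0\big[\e^{\nu\cdot B(\ell)}\phi(M_{0,\ell}z)\big].
\]
It consists of contractions, because $|\e^{\nu\cdot B(\ell)}|^2=\det M_{0,\ell}$, and it is strongly continuous. For $s>0$ we define contractions $O_{r,s}$ on $\cK$, and multiplication operators $\widehat O_{r,s}$ on $\cH$, by
\begin{align*}
(O_{0,s}\phi)(z)&=\phi(z+se_1),&\widehat O_{0,s}&=\exp(-s\e^{-h_1}),\\
(O_{r,s}\phi)(z)&=\e^{-sz_r}\phi(z),&\widehat O_{r,s}&=\exp(-s\e^{h_r})\qquad[1\le r\le n].
\end{align*}
Thus $r=0$ describes a source, and $r\ge1$ describes a probe in row $r$.

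The Hamiltonian of the open quantum Toda chain is
\[
H=\frac12\sum_{i=1}^n\partial_i^2-\sum_{i=1}^{n-1}\e^{h_i-h_{i+1}}.
\]
Every bounded symmetric function of $\lambda\in\cC_0$ acts on $\cH$ as a multiplier for the transform that diagonalizes $H$; see \S\ref{sec:W}. We use the same symbol for the function and the operator. Put
\[
G_r(\lambda)=\prod_{j=1}^r\prod_{i=1}^n\Gamma(\nu_j-\lambda_i),
\qquad\text{so that $G_0=1$ and $G_n=G$}.
\]
Although $1/G_r$ is unbounded for $r\ge1$, the multiplier $G_r^{-1}\e^{\ell H}$ is bounded for every $\ell>0$.

\begin{theorem}\label{th:factor}
There are bounded operators $\Lambda:\cK\to\cH$ and $\Pi:\cH\to\cK$ such that, for all $\ell,s>0$ and $0\le r\le n$,
\begin{align}
\Lambda\Pi&=G_n,\label{F1}\\
\Lambda O_{r,s}\Pi&=(G_n/G_r)\,\widehat O_{r,s}\,G_r,\label{F2}\\
P_\ell&=\Pi\,(G_n^{-1}\e^{\ell H})\,\Lambda.\label{F3}
\end{align}
\end{theorem}

\subsection{Whittaker functions}\label{sec:W}

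For $\alpha\in\CC$, $h\in\R^k$, and $y\in\R^{k-1}$ let
\[
\qq_\alpha(h,y)=\exp\bigg(\alpha([h]-[y])-\sum_{i=1}^{k-1}\big(\e^{h_i-y_i}+\e^{y_i-h_{i+1}}\big)\bigg).
\]
Givental's recursion defines the Whittaker functions: $\psi_\alpha(h)=\e^{\alpha h}$ when $k=1$, and
\[
\psi_{(\lambda_1,\ldots,\lambda_k)}(h)
=\int_{\R^{k-1}}\qq_{\lambda_k}(h,y)\,\psi_{(\lambda_1,\ldots,\lambda_{k-1})}(y)\,\d y .
\]
Clearly $|\psi_\lambda|\le\psi_{\operatorname{Re}\lambda}$ and $\psi_{\lambda+(c,\ldots,c)}(h)=\e^{c[h]}\psi_\lambda(h)$. We use four published facts. They can be found, up to the order of the coordinates and the sign of $\lambda$, in \cite{OC,COSZ,OSZ}.

\begin{enumerate}
\item[(W1)] $\psi_\lambda$ is entire and symmetric in $\lambda$. It satisfies $H\psi_\lambda=\frac12(\lambda\cdot\lambda)\psi_\lambda$ and $\psi_\lambda(h_1,\ldots,h_n)=\psi_{-\lambda}(-h_n,\ldots,-h_1)$.
\item[(W2)] (Plancherel theorem; see also \cite{Koz}.) The transform $\hat F(\lambda)=\int F\psi_{-\lambda}\,\d h$ extends from $C_c(\R^n)$ to a unitary map from $\cH$ onto the symmetric functions in $L^2(\cC_0,\sk)$. When $\hat F$ is integrable, $F=\int\hat F(\lambda)\psi_\lambda\,\sk(\d\lambda)$.
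\item[(W3)] (Baxter operator \cite{GLO}.) For $h,y\in\R^n$ let
\[
Q_\alpha(h,y)=\exp\bigg(\alpha([h]-[y])-\sum_{i=1}^n\e^{h_i-y_i}-\sum_{i=1}^{n-1}\e^{y_i-h_{i+1}}\bigg).
\]
If $\operatorname{Re}(\alpha-\lambda_i)>0$ for all $i$, then $\int Q_\alpha(h,y)\psi_\lambda(y)\,\d y=\psi_\lambda(h)\prod_i\Gamma(\alpha-\lambda_i)$.
\item[(W4)] (Stade's identity \cite{Stade,OSZ}.) If $s>0$ and $\operatorname{Re}(\lambda_i+\mu_j)>0$ for all $i,j$, then
\[
\int_{\R^n}\exp(-s\e^{h_n})\,\psi_\lambda(h)\psi_\mu(h)\,\d h
=s^{-[\lambda]-[\mu]}\prod_{i,j}\Gamma(\lambda_i+\mu_j).
\]
\end{enumerate}

The operator $-H$ has a smooth nonnegative potential, so it is essentially self-adjoint on $C_c^\infty(\R^n)$ \cite[Theorem X.28]{RS}. Its domain therefore contains every smooth $F\in\cH$ with $HF\in\cH$. By (W1) and (W2), $\e^{\ell H}$ is the multiplier $\e^{\ell\lambda\cdot\lambda/2}$.

\subsection{Splitting the Baxter operators}

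For $\operatorname{Re}\alpha>0$, let $C_i^\alpha$ denote convolution in the variable $h_i$ with the integrable function $v\mapsto\exp(\alpha v-\e^v)$. The Fourier transform of that function is a Gamma function and has no zeros, so $C_i^\alpha$ is bounded and injective on $\cH$. The same is true of $D_i$, multiplication by $\exp(-\e^{h_i-h_{i+1}})$. A comparison of kernels shows that
\[
Q_\alpha=C_1^\alpha D_1C_2^\alpha D_2\cdots D_{n-1}C_n^\alpha .
\]
In particular $Q_\alpha$ is bounded. Applying (W3) and Fubini's theorem to functions whose transforms are bounded with compact support, we see that $Q_\alpha$ is the multiplier $\prod_i\Gamma(\alpha-\lambda_i)$. Hence $G_r=Q_{\nu_r}\cdots Q_{\nu_1}$.

We now cut the $k$th Baxter operator at the $k$th coordinate. That is, we write $Q_{\nu_k}=U_kV_k$, where $U_1=I$ and
\[
U_k=C_1^{\nu_k}D_1\cdots C_{k-1}^{\nu_k}D_{k-1},\qquad
V_k=C_k^{\nu_k}D_k\cdots D_{n-1}C_n^{\nu_k}.
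\]
By \eqref{half}, the map $(\iota\phi)(h)=\e^{\nu\cdot h}\phi(\e^{h_1},\ldots,\e^{h_n})$ is unitary from $\cK$ onto $\cH$. Define
\begin{equation}\label{LP}
\Lambda=U_n\cdots U_1\,\iota,\qquad\Pi=\iota^{-1}V_n\cdots V_1 .
\end{equation}
Both are bounded, and $\Lambda$ is injective because each of its factors is.

\begin{lemma}\label{lem:split}
The operators in \eqref{LP} satisfy \eqref{F1} and \eqref{F2}.
\end{lemma}

\begin{proof}
The operator $U_j$ involves only $h_1,\ldots,h_j$, and $V_k$ involves only $h_k,\ldots,h_n$. So they commute when $j<k$, and consequently
\begin{equation}\label{merge}
(U_k\cdots U_j)(V_k\cdots V_j)=Q_{\nu_k}\cdots Q_{\nu_j}\qquad\text{whenever $j\le k$}.
\end{equation}
This proves \eqref{F1}.

Let $r\ge1$. Multiplication by a function of $h_r$ commutes with $U_j$ for $j\le r$ and with $V_k$ for $k>r$, since none of these convolves in $h_r$. Therefore
\[
\Lambda O_{r,s}\Pi=(U_n\cdots U_{r+1})(V_n\cdots V_{r+1})\,\widehat O_{r,s}\,(U_r\cdots U_1)(V_r\cdots V_1),
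\]
and \eqref{merge} gives \eqref{F2}.

Finally let $r=0$. The factor $C_1^{\nu_1}$ of $V_1$ commutes with $V_2,\ldots,V_n$. Thus $V_n\cdots V_1=C_1^{\nu_1}V'$, where $V'$ does not convolve in $h_1$ and so commutes with $\widehat O_{0,s}$. Now
\[
(\iota^{-1}C_1^{\nu_1}F)(z)=\prod_{k=2}^nz_k^{-\nu_k}
\int_\R\e^{-\nu_1y}\exp(-z_1\e^{-y})\,F(y,\log z_2,\ldots,\log z_n)\,\d y .
\]
Replacing $z_1$ by $z_1+s$ multiplies the integrand by $\exp(-s\e^{-y})$. Hence $O_{0,s}\Pi=\Pi\widehat O_{0,s}$, and \eqref{F2} follows from \eqref{F1}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{th:factor}}

The next lemma is O'Connell's intertwining relation \cite{OC}. We give a proof, since we need it as an identity between bounded operators.

\begin{lemma}\label{lem:intertwine}
$\Lambda P_\ell=\e^{\ell H}\Lambda$ for every $\ell>0$.
\end{lemma}

\begin{proof}
We regard functions of $z$ as functions of $h=\log z$. For $0\le k\le n$ let
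\[
\cL_k=H^{(k)}+\sum_{i>k}\Big\{\tfrac12(\partial_i+\nu_i)^2+\e^{h_{i-1}-h_i}\partial_i\Big\}
\qquad[\e^{h_0}=0],
\]
where $H^{(k)}$ is the Toda Hamiltonian in $h_1,\ldots,h_k$. Then $\cL_n=H$, and $\cL_0$ generates $P_\ell$ by \eqref{flow}. Since $\e^{\nu_kh_k}$ commutes with $U_1,\ldots,U_k$, we have $\Lambda=\widetilde U_n\cdots\widetilde U_1$, where $\widetilde U_k=\e^{\nu_kh_k}U_k$. For $k\ge2$,
\[
(\widetilde U_kF)(h)=\int_{\R^{k-1}}\qq_{\nu_k}\big((h_1,\ldots,h_k),y\big)\,F(y,h_k,\ldots,h_n)\,\d y .
\]
These operators preserve the class of smooth functions all of whose derivatives grow at most exponentially. We claim that on this class
\begin{equation}\label{step}
\cL_k\widetilde U_k=\widetilde U_k\cL_{k-1}.
\end{equation}

The case $k=1$ is immediate. For $k\ge2$ write $\qq=\qq_{\nu_k}$, $a_i=\e^{h_i-y_i}$, and $b_i=\e^{y_i-h_{i+1}}$, with $a_k=b_0=0$. Then
\[
\partial_{h_i}\log\qq=\nu_k-a_i+b_{i-1},\qquad
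\partial_{y_i}\log\qq=-(\nu_k-a_i+b_i),
\]
and the Laplacians of $\log\qq$ in $h$ and in $y$ are equal. Because $a_ib_i=\e^{h_i-h_{i+1}}$ and $a_ib_{i-1}=\e^{y_{i-1}-y_i}$, we obtain
\[
H^{(k)}_h\qq=\big(H_y^{(k-1)}+\tfrac12\nu_k^2\big)\qq .
\]
The kernel decays doubly exponentially in $y$, so we may differentiate under the integral and integrate by parts. Using also $\partial_{h_k}\qq=(\nu_k+b_{k-1})\qq$, we find that
\[
H^{(k)}\widetilde U_kF=\widetilde U_k\Big(H^{(k-1)}+\tfrac12\nu_k^2+(\nu_k+\e^{h_{k-1}-h_k})\partial_k+\tfrac12\partial_k^2\Big)F .
\]
The terms of $\cL_k$ with $i>k$ commute with $\widetilde U_k$. This proves \eqref{step}, and hence $H\Lambda=\Lambda\cL_0$ on the class.

Now let $\phi\in C_c^\infty((0,\infty)^n)$. The matrix $M_{0,\ell}$ has moments of all orders, so $P_\ell\phi$ is smooth with bounded derivatives in $z$, and belongs to the class. By It\^o's formula and Kolmogorov's backward equation, $\ell\mapsto P_\ell\phi$ is continuously differentiable in $\cK$, with derivative $P_\ell\cL_0\phi=\cL_0P_\ell\phi$. Therefore $F_\ell=\Lambda P_\ell\phi$ is continuously differentiable in $\cH$, lies in the domain of $H$, and solves $\partial_\ell F_\ell=HF_\ell$. It follows that $F_\ell=\e^{\ell H}\Lambda\phi$. Such $\phi$ are dense in $\cK$.
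\end{proof}

Only \eqref{F3} remains. By \eqref{F1} and Lemma \ref{lem:intertwine},
\[
\Lambda\,\Pi(G_n^{-1}\e^{\ell H})\Lambda=\e^{\ell H}\Lambda=\Lambda P_\ell .
\]
Since $\Lambda$ is injective, Theorem \ref{th:factor} follows.\qed

\section{Proof of Theorem \ref{th:main}}

We continue to assume \eqref{half}, and now allow probes in every row. Give each point $x_k$ a label $r_k\in\{0,\ldots,n\}$, and suppose that both $0$ and $n$ occur. Let $f=\sum_{k:\,r_k=0}s_k\delta_{x_k}$, and abbreviate $O_k=O_{r_k,s_k}$ and $\widehat O_k=\widehat O_{r_k,s_k}$.

\begin{theorem}[A space-time trace formula]\label{th:trace}
The operator in brackets below is of trace class on $\cH$, and
\begin{multline*}
\E_0\bigg[\frac{\e^{\nu\cdot B(L)}}{\Delta}
\exp\Big(-\sum_{k:\,r_k\ge1}s_kZ_{r_k}(x_k)\Big)\bigg]\\
=\Tr\bigg[\e^{x_1H}\,\widehat O_1\,\frac{G_{r_1}}{G_{r_2}}\e^{(x_2-x_1)H}\,
\widehat O_2\,\frac{G_{r_2}}{G_{r_3}}\e^{(x_3-x_2)H}\cdots
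\widehat O_m\,\frac{G_{r_m}}{G_{r_1}}\e^{(L-x_m)H}\bigg].
\end{multline*}
\end{theorem}

In words, the circumference is the inverse temperature of the Toda chain, the row of a probe selects a particle, and Baxter operators move between rows. We prove the theorem by computing in two ways the trace of
\begin{equation}\label{T}
T=P_{x_1}O_1P_{x_2-x_1}O_2\cdots O_mP_{L-x_m}.
\end{equation}

\subsection{The effect of sources and probes}

For $|c|<\frac12$ let $\cH_c=\{F:\e^{-c[h]}F\in\cH\}$. By (W2), the map $F\mapsto\hat F|_{\cC_c}$ is unitary from $\cH_c$ onto the symmetric functions in $L^2(\cC_c,\sk)$. Parseval's identity takes the form
\begin{equation}\label{Pars}
\int F_1F_2\,\d h=\int_{\cC_c}\hat F_1(-\lambda)\hat F_2(\lambda)\,\sk(\d\lambda)
\qquad[F_1\in\cH_{-c},\ F_2\in\cH_c].
\end{equation}
Every $\widehat O_k$ is a contraction on every $\cH_c$.

Call $\Phi$ \emph{admissible} if it is $\e^{\ell\lambda\cdot\lambda/2}$, for some $\ell>0$, times a finite product of functions $G_r^{\pm1}$. Such a $\Phi$ is a bounded multiplier on each $\cH_c$, and these operators agree on the intersections $\cH_c\cap\cH_{c'}$. Indeed, if $F_1,F_2\in C_c(\R^n)$, then their transforms are entire and bounded on vertical strips. The density of $\sk$ is entire as well. So \eqref{Pars} and Cauchy's theorem show that $\int F_1\,\Phi F_2\,\d h$ does not depend on $c$, and $C_c(\R^n)$ is dense in $\cH_c\cap\cH_{c'}$.

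\begin{lemma}\label{lem:HS}
Let $\delta>0$ and $|c|,|c'|<\frac12$. Suppose that either $r_k=n$ and $c'<c$, or $r_k=0$ and $c'>c$. Put $\epsilon_k=1$ in the first case and $\epsilon_k=-1$ in the second. Then the operator $N_k=\e^{\delta H}\widehat O_k\e^{\delta H}$ on $\cH_c$ also maps $\cH_c$ into $\cH_{c'}$, and as such is Hilbert--Schmidt. In the transformed variables its kernel is
\begin{equation}\label{kernel}
\e^{\delta\mu\cdot\mu/2}\,\cV_k(\mu,\lambda)\,\e^{\delta\lambda\cdot\lambda/2}
\qquad[\mu\in\cC_{c'},\ \lambda\in\cC_c].
\end{equation}
\end{lemma}

\begin{proof}
The function $\cV_k$ is bounded on $\cC_{c'}\times\cC_c$. So \eqref{kernel} defines a Hilbert--Schmidt operator $N_k':\cH_c\to\cH_{c'}$. Let $F_1,F_2\in C_c(\R^n)$. By \eqref{Pars},
\[
\int F_1\,N_kF_2\,\d h=\int(\e^{\delta H}F_1)\,\widehat O_k\,(\e^{\delta H}F_2)\,\d h.
\]
We may compute $\e^{\delta H}F_1$ in $\cH_{-c'}$, and therefore
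\[
\e^{\delta H}F_1=\int_{\cC_{c'}}\e^{\delta\mu\cdot\mu/2}\hat F_1(-\mu)\psi_{-\mu}\,\sk(\d\mu),
\qquad
\e^{\delta H}F_2=\int_{\cC_c}\e^{\delta\lambda\cdot\lambda/2}\hat F_2(\lambda)\psi_\lambda\,\sk(\d\lambda).
\]
Stade's identity (W4), combined with the reflection in (W1) when $r_k=0$, gives
\[
\int\psi_{-\mu}\,\widehat O_k\,\psi_\lambda\,\d h=\cV_k(\mu,\lambda).
\]
The same identity at $(\operatorname{Re}\mu,\operatorname{Re}\lambda)$ bounds the integral of the absolute value, so Fubini's theorem applies. It shows that $N_kF_2=N_k'F_2$. Both operators are continuous from $\cH_c$ to $L^2_{\rm loc}(\R^n)$, so they agree on all of $\cH_c$.
\end{proof}

\begin{lemma}\label{lem:Toda}
The operator $T$ and the operator in Theorem \ref{th:trace} are of trace class and have the same trace. If every $r_k$ is $0$ or $n$, then that trace is $\cI_n(\nu;f,g)$.
\end{lemma}

\begin{proof}
Choose $\delta>0$ so that $2\delta$ is less than every time that appears in \eqref{T}. Define $N_k=\e^{\delta H}\widehat O_k\e^{\delta H}$ for all $k$, and
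\[
\Phi_k=\frac{G_{r_k}}{G_{r_{k+1}}}\,\e^{(\ell_k-2\delta)H},\qquad
S=N_1\Phi_1N_2\cdots\Phi_{m-1}N_m .
\]
Substituting \eqref{F3} into \eqref{T} and then using \eqref{F2}, we get
\begin{equation}\label{TS}
T=\Pi\,\big(G_{r_1}^{-1}\e^{(x_1-\delta)H}\big)\,S\,
\big(G_{r_m}G_n^{-1}\e^{(L-x_m-\delta)H}\big)\,\Lambda .
\end{equation}

Since both $0$ and $n$ occur as labels, we can choose $c_0,\ldots,c_m\in(-\frac12,\frac12)$, with $c_0=c_m=0$, so that $c_k-c_{k-1}$ is positive if $r_k=n$, negative if $r_k=0$, and zero otherwise. Apply the factors of $S$ to an element of $\cH_0$, from right to left. After $N_k$ has acted, the result lies in $\cH_0\cap\cH_{c_{k-1}}$. This follows by induction from Lemma \ref{lem:HS} and the agreement of multipliers on intersections.

So $S$ is also the composition of the bounded maps $N_k:\cH_{c_k}\to\cH_{c_{k-1}}$ and $\Phi_k:\cH_{c_k}\to\cH_{c_k}$. At least two of these are Hilbert--Schmidt, and hence $S$ is of trace class. By \eqref{TS}, \eqref{F1}, and the cyclic property of the trace, both operators in the lemma are of trace class with trace $\Tr(S\Phi_m)$.

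If every label is $0$ or $n$, then $S\Phi_m$ is a product of $m\ge2$ Hilbert--Schmidt operators $N_k\Phi_k$. Its trace is the cyclic integral of their kernels, and by \eqref{kernel} that integral is \eqref{I}.
\end{proof}

\subsection{The effect of periodicity}

\begin{lemma}\label{lem:fixed}
$\Tr T$ equals the expectation in Theorem \ref{th:trace}.
\end{lemma}

\begin{proof}
For $z\in(0,\infty)^n$, let $z(\cdot)$ start at $z(0)=z$, follow \eqref{flow}, and jump by $s_ke_1$ at each $x_k$ with $r_k=0$. Then $z(L)=Mz+v$, where
\[
M=M_{0,L}\qquad\text{and}\qquad v=\sum_{k:\,r_k=0}s_kM_{x_k,L}e_1\in(0,\infty)^n .
\]
Let $w(z)=\exp\{-\sum_{k:\,r_k\ge1}s_kz_{r_k}(x_k)\}$. This random function is continuous and nonincreasing in each coordinate of $z$. Because $B$ has independent increments,
\[
(T\phi)(z)=\E_0\big[\e^{\nu\cdot B(L)}w(z)\,\phi(Mz+v)\big].
\]

Let $\chi_\varepsilon$ be a continuous probability density supported in $[0,\varepsilon]^n$, and define $(R_\varepsilon\phi)(z)=\int\chi_\varepsilon(\eta)\phi(z+\eta)\,\d\eta$. These contractions converge strongly to the identity as $\varepsilon\downarrow0$. Since $T$ is of trace class, $\Tr(TR_\varepsilon)\to\Tr T$. The operator $TR_\varepsilon$ has the continuous kernel
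\[
(z,z')\mapsto\E_0\big[\e^{\nu\cdot B(L)}w(z)\,\chi_\varepsilon(z'-Mz-v)\big].
\]
When a trace-class operator on $L^2$ of an open subset of $\R^n$ has a continuous kernel, its trace is the integral of the kernel over the diagonal; see Brislawn \cite{Bri}. Thus
\[
\Tr(TR_\varepsilon)=\int_{(0,\infty)^n}
\E_0\big[\e^{\nu\cdot B(L)}w(z)\,\chi_\varepsilon((I-M)z-v)\big]\,\d z .
\]

If $B_j(L)\ge0$ for some $j$, then the $j$th coordinate of $(I-M)z-v$ is negative, and the integrand vanishes. Otherwise $\det(I-M)=\Delta>0$, and $(I-M)^{-1}=\sum_{i\ge0}M^i$ maps $(0,\infty)^n$ into itself. The substitution $\eta=(I-M)z-v$ gives
\begin{equation}\label{KR}
\Tr(TR_\varepsilon)=\E_0\bigg[\frac{\e^{\nu\cdot B(L)}}{\Delta}
\int\chi_\varepsilon(\eta)\,w\big(z^*+(I-M)^{-1}\eta\big)\,\d\eta\,;\ \Delta>0\bigg],
\qquad z^*=(I-M)^{-1}v .
\end{equation}

The point $z^*$ is the only initial value with $z(L)=z(0)$. So its trajectory is $(Z_1,\ldots,Z_n)$, and
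\[
w(z^*)=\exp\Big(-\sum_{k:\,r_k\ge1}s_kZ_{r_k}(x_k)\Big).
\]
By the monotonicity of $w$, the random variable in \eqref{KR} has modulus at most $\e^{[B(L)]/2}\Delta^{-1}w(z^*)$. Some probe lies in row $n$, so this bound is integrable by \eqref{dom}. That justifies our use of Fubini's theorem, and lets us send $\varepsilon\downarrow0$ by dominated convergence.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:main}}

Lemmas \ref{lem:Toda} and \ref{lem:fixed} together prove Theorem \ref{th:trace}. When every label is $0$ or $n$, they also show that
\begin{equation}\label{final}
\E_0\Big[\e^{\nu\cdot B(L)}\Delta^{-1}\e^{-\langle g,Z_n\rangle}\Big]=\cI_n(\nu;f,g)
\end{equation}
for all $\nu$ that satisfy \eqref{half}, and for one choice of contours that satisfies \eqref{c}.

The solutions $(c_1,\ldots,c_m)$ of \eqref{c} form an open convex set, over which the integrand of \eqref{I} is analytic and has Gaussian decay. By Cauchy's theorem, \eqref{I} does not depend on the choice. Since all the contours can be moved together as far to the left as we wish, $\cI_n(\cdot\,;f,g)$ is an entire function on $\CC^n$. By \eqref{dom}, so is the left side of \eqref{final}.

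Two entire functions that agree on $(\frac12+\ii\R)^n$ agree everywhere. Hence \eqref{final} holds for $\nu\in\R^n$. For such $\nu$, the Cameron--Martin formula shows that its left side equals $\e^{L\nu\cdot\nu/2}\,\E_\nu[\Delta^{-1}\e^{-\langle g,Z_n\rangle}]$. This proves Theorem \ref{th:main}.\qed

\begin{thebibliography}{99}\small

\bibitem{ACS} A. Aggarwal, I. Corwin, and D. Schmid. Periodic directed landscape. arXiv:2607.18104 (2026).

\bibitem{AKQ} T. Alberts, K. Khanin, and J. Quastel. The intermediate disorder regime for directed polymers in dimension $1+1$. \emph{Ann. Probab.} 42 (2014).

\bibitem{ACQ} G. Amir, I. Corwin, and J. Quastel. Probability distribution of the free energy of the continuum directed random polymer in $1+1$ dimensions. \emph{Comm. Pure Appl. Math.} 64 (2011).

\bibitem{AB} M. F. Atiyah and R. Bott. A Lefschetz fixed point formula for elliptic complexes I. \emph{Ann. of Math.} 86 (1967).

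\bibitem{BLL} J. Baik, Y. Liao, and Z. Liu. Periodic KPZ fixed point with general initial conditions. arXiv:2603.01964 (2026).

\bibitem{BL1} J. Baik and Z. Liu. Fluctuations of TASEP on a ring in relaxation time scale. \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{BL2} J. Baik and Z. Liu. Multipoint distribution of periodic TASEP. \emph{J. Amer. Math. Soc.} 32 (2019).

\bibitem{BLD} G. Barraquand and P. Le Doussal. Large time cumulants of the KPZ equation on an interval. arXiv:2504.18292 (2025).

\bibitem{Bri} C. Brislawn. Kernels of trace class operators. \emph{Proc. Amer. Math. Soc.} 104 (1988).

\bibitem{BD} \'E. Brunet and B. Derrida. Probability distribution of the free energy of a directed polymer in a random medium. \emph{Phys. Rev. E} 61 (2000).

\bibitem{CGS} I. Corwin, Y. Gu, and E. Sorensen. Periodic Pitman transforms and jointly invariant measures. arXiv:2409.03613 (2024).

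\bibitem{COSZ} I. Corwin, N. O'Connell, T. Sepp\"al\"ainen, and N. Zygouras. Tropical combinatorics and Whittaker functions. \emph{Duke Math. J.} 163 (2014).

\bibitem{DW} A. B. Dieker and J. Warren. Determinantal transition kernels for some interacting particles on the line. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 44 (2008).

\bibitem{DGK} A. Dunlap, Y. Gu, and T. Komorowski. Fluctuation exponents of the KPZ equation on a large torus. \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{GLO} A. Gerasimov, D. Lebedev, and S. Oblezin. Baxter operator and Archimedean Hecke algebra. \emph{Comm. Math. Phys.} 284 (2008).

\bibitem{GK} Y. Gu and T. Komorowski. KPZ on torus: Gaussian fluctuations. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60 (2024).

\bibitem{HW} J. He and M. Wheeler. Periodic $q$-Whittaker and Hall--Littlewood processes. Preprint (2023).

\bibitem{IMS} T. Imamura, M. Mucciconi, and T. Sasamoto. Skew RSK dynamics: Greene invariants, affine crystals and applications to $q$-Whittaker polynomials. \emph{Forum Math. Pi} 11 (2023).

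\bibitem{KKM} D. Khoshnevisan, K. Kim, and C. Mueller. Dissipation in parabolic SPDEs II: Oscillation and decay of the solution. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 59 (2023).

\bibitem{Koz} K. K. Kozlowski. Unitarity of the SoV transform for the Toda chain. \emph{Comm. Math. Phys.} 334 (2015).

\bibitem{LSW} Z. Liu, A. Saenz, and D. Wang. Integral formulas of ASEP and $q$-TAZRP on a ring. \emph{Comm. Math. Phys.} 379 (2020).

\bibitem{NZ} V.-L. Nguyen and N. Zygouras. Variants of geometric RSK, geometric PNG, and the multipoint distribution of the log-gamma polymer. \emph{Int. Math. Res. Not.} (2017).

\bibitem{Nica} M. Nica. Intermediate disorder limits for multi-layer semi-discrete directed polymers. \emph{Electron. J. Probab.} 26 (2021).

\bibitem{OC} N. O'Connell. Directed polymers and the quantum Toda lattice. \emph{Ann. Probab.} 40 (2012).

\bibitem{OSZ} N. O'Connell, T. Sepp\"al\"ainen, and N. Zygouras. Geometric RSK correspondence, Whittaker functions and symmetrized random polymers. \emph{Invent. Math.} 197 (2014).

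\bibitem{OY} N. O'Connell and M. Yor. Brownian analogues of Burke's theorem. \emph{Stochastic Process. Appl.} 96 (2001).

\bibitem{Pro} S. Prolhac. Finite-time fluctuations for the totally asymmetric exclusion process. \emph{Phys. Rev. Lett.} 116 (2016).

\bibitem{RS} M. Reed and B. Simon. \emph{Methods of Modern Mathematical Physics II.} Academic Press, 1975.

\bibitem{SS} T. Sasamoto and H. Spohn. One-dimensional Kardar--Parisi--Zhang equation: An exact solution and its universality. \emph{Phys. Rev. Lett.} 104 (2010).

\bibitem{Stade} E. Stade. Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals. \emph{Israel J. Math.} 127 (2002).

\end{thebibliography}
\end{document}
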